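\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\oX}{\overline{X}}

\begin{document}
\title{Topology of Poincar\'e--Einstein fillings at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $N$ and $B$ be closed manifolds, with $N$ of positive scalar curvature and $B$ large.
We show that the projection $N\times B\to B$ extends to every Poincar\'e--Einstein filling.
When $B$ is a circle, this gives a minimal temperature for Euclidean anti-de Sitter black holes,
with no symmetry assumption on the filling.
\end{abstract}
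\maketitle

\section{Introduction and statement}

A \emph{Poincar\'e--Einstein filling} of a closed conformal manifold $(M^n,[h])$, $n\geq 3$, is a compact
connected manifold $\oX$ with boundary $M$ whose interior $X$ carries a conformally compact metric $g$,
with $\Ric_g=-ng$ and conformal infinity $[h]$. Several results bear on the topology of $\oX$ when $h$
has positive scalar curvature. We write $S^k_\lambda$ for the round sphere of radius $\lambda$.
\begin{itemize}
\item Hawking and Page \cite{hp} found that the AdS--Schwarzschild metrics on $S^2\times D^2$ fill
$S^2_1\times S^1_\lambda$ only for $\lambda\leq 1/\sqrt3$. Thus their temperature $1/(2\pi\lambda)$ is bounded
from below. Witten \cite{witten} interpreted the non-contractibility of the circle at low temperature as
confinement in the dual gauge theory. Aharony, Urbach and Weiss \cite{auw} studied the analogous transition
for symmetric fillings of products of spheres.
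\item Witten and Yau \cite{wy} and Cai and Galloway \cite{cg} proved that $M$ is connected and that
$\pi_1(M)\to\pi_1(\oX)$ is onto.
\item Anderson \cite{anderson} studied arbitrary Einstein metrics on $S^2\times D^2$ by extending the Killing
fields of the boundary to the interior. Delay \cite{delay} has since shown that Killing fields
need not extend in general.
\item Gursky and Han \cite{gh}, and Gursky, Han and Stolz \cite{ghs}, obtained an index obstruction to the
existence of $g$ on a given spin manifold of dimension $4k$.
\item Chang, Yang and Zhang \cite{cyz} showed that for $\lambda$ large the only filling of
$S^{n-1}_1\times S^1_\lambda$ is the hyperbolic one. They rely on the pinching theorem of Li, Qing and
Shi \cite{lqs}, which requires the Yamabe constant of $M$ to be close to that of $S^n$.
\end{itemize}
This leaves open whether the minimal temperature is due to symmetry and to the special features of the
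round sphere, or to positive scalar curvature alone. Given any closed manifold $N$ of positive scalar
curvature, must the circle be non-contractible in every filling of $N\times S^1_\lambda$ once $\lambda$ is
large? We show that it must, and that the circle can be replaced by any closed manifold.

Call a closed Riemannian manifold $B$ \emph{large} if its sectional curvatures lie in
$[-\frac1{16},\frac1{16}]$ and its injectivity radius is at least $4\pi$. Every closed manifold
becomes large after rescaling.

\begin{theorem}\label{main}
Let $(M^n,h)$ be closed, with $\scal_h\geq n(n-1)$. Let $f:M\to B$ be a map of one of the following types:
\begin{enumerate}
\item a Riemannian submersion with minimal fibers onto a circle of length greater than $4\pi/\sqrt3$;
\item a Riemannian submersion with minimal fibers onto a large manifold;
\item a $(2+3a)^{-1}$-Lipschitz map to a large manifold, where $a\geq0$ is such that
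$\Ric_h\geq-(n-1)a^2h$.
\end{enumerate}
Then $f$ extends to a continuous map $\oX\to B$ for every Poincar\'e--Einstein filling $\oX$ of $(M,[h])$.
\end{theorem}

The filling may have any topology, and need not be static, spin or orientable. Cases (1) and (2) include
Riemannian products, and their constants are independent of the dimension and of the fiber.
No lower bound on the Yamabe constant enters. There is also a local statement, in which even the sign of
the Yamabe constant is arbitrary.

\begin{theorem}\label{local}
Let $N^{n-k}$ be closed, with $\scal_N\geq n(n-1)$, and let $D^k$ be the closed Euclidean ball of
radius $20$, $k\geq1$. Assume that $N\times D^k$ is conformally embedded in a closed manifold $(M^n,[h])$.
Consider the map $M\to D^k/\partial D^k=S^k$ which projects $N\times D^k$ onto $D^k$ and sends the rest of $M$
to the base point. This map extends continuously to every Poincar\'e--Einstein filling of $(M,[h])$.
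\end{theorem}

The main step is a lower bound for the distance between two points near infinity, in terms of the conformal
class alone (Proposition \ref{twopoint}). Positive scalar curvature gives a competing upper bound for the
depth of $X$. Together they force the boundary points nearest to any given point of $X$ to have nearby
images in $B$.

\section{The normal form and the second variation}

We assume that $g$ is conformally compact of class $C^2$ and that $h$ is smooth. We need the following
description of $g$ near infinity, due to Fefferman and Graham \cite{fg}, with the boundary regularity
established by Chru\'sciel, Delay, Lee and Skinner \cite[Theorem A]{cdls}.

\begin{theorem}[\cite{fg,cdls}]\label{normal}
For every smooth metric $h$ in the conformal infinity, there is a collar $[0,x_0]\times M\subset\oX$ on which
\[
g=x^{-2}\bar g,\qquad \bar g=dx^2+h_x,\qquad h_x=h-x^2P+O(x^3).
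\]
The family $h_x$ is smooth for $x>0$ and of class $C^3$ up to $x=0$. Here $P$ is the Schouten tensor
of $h$, so $\tr_hP=\scal_h/(2(n-1))$.
\end{theorem}

The proofs use only this normal form and the inequality $\Ric_g\geq-ng$. The latter enters through a
classical comparison lemma (see for instance Kasue \cite{kasue}). The mean curvature of a hypersurface with
respect to a unit normal $\nu$ is $H=\mathrm{div}\,\nu$.

\begin{lemma}\label{comparison}
Let $\gamma:[0,\ell]\to X$ be a unit speed geodesic, with $\ell>0$.
\begin{enumerate}
\item Suppose that $\gamma$ is a shortest path from $\gamma(0)$ to a hypersurface, whose mean curvature
with respect to $\gamma'(\ell)$ is $H$. Then $H\leq n\coth\ell$.
\item Suppose that $\gamma$ is a shortest path between two hypersurfaces, whose mean curvatures with respect to
$-\gamma'(0)$ and $\gamma'(\ell)$ are $H_1$ and $H_2$. Then $H_1+H_2\leq 2n\tanh(\ell/2)$.
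\end{enumerate}
\end{lemma}
\begin{proof}
Let $E_1,\ldots,E_n$ be parallel orthonormal fields normal to $\gamma$, and let $u''=u$. In case (2), the sum
of the second variations of length in the directions $uE_j$ gives
\[
H_1u(0)^2+H_2u(\ell)^2\leq\int_0^\ell\left(nu'^2-\Ric_g(\gamma',\gamma')u^2\right)ds
\leq n\big[uu'\big]_0^\ell .
\]
Take $u(s)=\cosh(s-\ell/2)$. In case (1) take $u(s)=\sinh s$, for which the term at $s=0$ is absent.
\end{proof}

\section{Graphs near infinity}

Let $\Delta=\mathrm{div}\,\nabla$ be the Laplacian of $h$. For $\sigma\in C^\infty(M)$ put
\begin{equation}\label{defS}
S(\sigma):=\frac{\scal_h}{n(n-1)}\,\sigma^2+\frac2n\,\sigma\Delta\sigma-|d\sigma|^2.
\end{equation}
On the set $\{\sigma>0\}$, the metric $\sigma^{-2}h$ has scalar curvature $n(n-1)S(\sigma)$.
For small $\delta>0$, consider the graph
\[
\Sigma_\delta(\sigma):=\{(\delta\sigma(\xi),\xi):\ \sigma(\xi)>0\}\subset X.
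\]
It is a properly embedded hypersurface, possibly non-compact, which bounds the region
$\{0<x\leq\delta\sigma\}$. We orient it by the normal pointing into that region.

The next formula underlies the arguments of \cite{wy,cg}. We need it up to the zero set of $\sigma$.

\begin{lemma}\label{mean}
Fix $\sigma\in C^\infty(M)$. As $\delta\to0$, the mean curvature of $\Sigma_\delta(\sigma)$ satisfies
\[
H=n\left(1+\tfrac12\delta^2S(\sigma)\right)+O(\delta^3),
\]
uniformly on $\{\sigma>0\}$.
\end{lemma}
\begin{proof}
Let $F:=\delta\sigma-x$ and $w:=|dF|_{\bar g}^{-1}=(1+\delta^2|d\sigma|^2_{h_x})^{-1/2}$. The unit normal
for $\bar g$ is $\bar\nu=w\nabla^{\bar g}F$, and $w=1+O(\delta^2)$ in $C^1$. Along the graph we have
$x=\delta\sigma$, so Theorem \ref{normal} shows that the mean curvature for $\bar g$ is
\[
\bar H=\delta\Delta_{h_x}\sigma-\tfrac12\tr_{h_x}(\partial_xh_x)+O(\delta^2)
=\delta\left(\Delta\sigma+\sigma\,\tr_hP\right)+O(\delta^2).
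\]
Under the conformal change $g=x^{-2}\bar g$ this becomes $H=x\bar H-n\bar\nu(x)=x\bar H+nw$. Hence
\[
H=n+\delta^2\left(\sigma\Delta\sigma+\sigma^2\tr_hP-\tfrac n2|d\sigma|^2\right)+O(\delta^3).
\]
We never divided by $\sigma$, so the error terms are uniform.
\end{proof}

Call $\sigma\in C^\infty(M)$ \emph{admissible} if $S(\sigma)\geq-1$ on $\{\sigma>0\}$. The equation
$S(\sigma)=-1$ is that of Loewner and Nirenberg \cite{ln}. Since $S(c\sigma)=c^2S(\sigma)$, every smooth
function has an admissible positive multiple. For distinct points $\xi,\eta\in M$ define
\[
K(\xi,\eta):=\sup\,\sigma_1(\xi)\sigma_2(\eta),
\]
where $\sigma_1,\sigma_2$ range over the admissible functions such that $\{\sigma_1>0\}$ and
$\{\sigma_2>0\}$ are disjoint neighborhoods of $\xi$ and $\eta$ respectively. The function $K$ depends
only on $(M,h)$.

\section{Distances and nearest points in the filling}

The following estimate holds with no curvature assumption on $h$.

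\begin{proposition}\label{twopoint}
For $\xi\neq\eta$ in $M$ and $0<x_1,x_2\leq x_0$,
\[
\dist_g\big((x_1,\xi),(x_2,\eta)\big)\geq\log\frac{4K(\xi,\eta)}{x_1x_2}.
\]
\end{proposition}
\begin{proof}
Let $\sigma_1,\sigma_2$ be as in the definition of $K(\xi,\eta)$. For a suitable constant $C$ and all small
$\epsilon>0$, the functions $(1+C\epsilon)^{-1/2}(\sigma_j-\epsilon)$ are again admissible. We may therefore
assume that $\{\sigma_1>0\}$ and $\{\sigma_2>0\}$ have disjoint closures. Then the graphs
$\Sigma_j:=\Sigma_\delta(\sigma_j)$ have disjoint closures in $\oX$.

The distance $\ell$ between $\Sigma_1$ and $\Sigma_2$ is attained. To see this, note that $|d\log x|_g=1$.
If $x(q)$ is small enough, a path of length at most $\ell+1$ starting at $q$ therefore stays in
$\{x\leq e^{\ell+1}x(q)\}$, and its $\bar g$-length is at most $(\ell+1)e^{\ell+1}x(q)$. For $x(q)$ small, it
cannot join one graph to the other. So the endpoints of a minimizing sequence of paths remain in a compact
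subset of $X$.

A shortest geodesic from $\Sigma_1$ to $\Sigma_2$ meets these graphs only at its endpoints, so it runs outside
the two regions $\{0<x<\delta\sigma_j\}$. The normals in Lemma \ref{comparison}(2) are thus those of
Lemma \ref{mean}. Since $S(\sigma_j)\geq-1$, the two lemmas give
\[
1-\frac{2}{e^\ell+1}=\tanh\frac\ell2\geq1-\frac{\delta^2}{2}-O(\delta^3),
\]
that is, $\ell\geq\log(4/\delta^2)-O(\delta)$.

For $\delta$ small, join $(x_1,\xi)$ to $\Sigma_1$ and $(x_2,\eta)$ to $\Sigma_2$ by vertical segments.
By the triangle inequality,
\[
\ell\leq\dist_g\big((x_1,\xi),(x_2,\eta)\big)
+\log\frac{x_1}{\delta\sigma_1(\xi)}+\log\frac{x_2}{\delta\sigma_2(\eta)}.
\]
The terms in $\log\delta$ cancel between the two bounds for $\ell$. Let $\delta\to0$, and then take the supremum
over $\sigma_1,\sigma_2$.
\end{proof}

The constant $4$ is the one found in the upper half-space, with $\sigma_1=-\sigma_2$ the signed distance to the
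hyperplane bisecting $\xi$ and $\eta$.

Now fix a smooth function $\rho>0$ on $M$, and let
\[
X_\delta:=X\setminus\{x<\delta\rho\}.
\]
This is a compact manifold with boundary $\Sigma_\delta(\rho)$. We identify this boundary with $M$ by
projection; the identification extends to a homeomorphism $X_\delta\to\oX$. For $p\in X_\delta$, let
$A(p)\subset M$ be the non-empty compact set of points of $\partial X_\delta$ nearest to $p$.

\begin{proposition}\label{feet}
Let $\theta>1$. If $\delta$ is small enough, then for every $p\in X_\delta$ and all distinct
$\xi,\eta\in A(p)$ with $S(\rho)(\xi)\geq1$ we have
\[
K(\xi,\eta)\leq\theta\,\rho(\xi)\rho(\eta).
\]
\end{proposition}
\begin{proof}
Let $\ell$ be the distance from $p$ to $\partial X_\delta$. It is positive, because $\xi\neq\eta$.
Apply Lemma \ref{comparison}(1) to a shortest path from $p$ to $(\delta\rho(\xi),\xi)$. Together with
Lemma \ref{mean}, it yields
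\[
1+\frac{2}{e^{2\ell}-1}=\coth\ell\geq1+\frac{\delta^2}{2}-C\delta^3,
\]
with $C$ independent of $p$ and $\xi$. Hence $e^{2\ell}\leq4\theta/\delta^2$ for $\delta$ small.
The points $(\delta\rho(\xi),\xi)$ and $(\delta\rho(\eta),\eta)$ are joined through $p$ by a path of
length $2\ell$. By Proposition \ref{twopoint},
\[
\frac{4K(\xi,\eta)}{\delta^2\rho(\xi)\rho(\eta)}\leq e^{2\ell}\leq\frac{4\theta}{\delta^2}.\qedhere
\]
\end{proof}

To pass from nearest points to a continuous map we straighten simplices, as in Gromov's lower bound for the
filling radius \cite{gromov}. An open set $C\subset B$ is called \emph{convex} if any two of its points are
joined by exactly one minimizing geodesic of $B$, and this geodesic lies in $C$. Open half-circles in a circle
are convex. In a large manifold, so are the open balls of radius less than $2\pi$, by Whitehead's estimate for
the convexity radius \cite[Theorem 5.14]{ce}.

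\begin{lemma}\label{extension}
Let $B$ be a closed Riemannian manifold and $f:M\to B$ a continuous map. Assume that for every
$p\in X_\delta$ the set $f(A(p))$ lies in some convex open subset of $B$. Then $f$ extends continuously
to $\oX$.
\end{lemma}
\begin{proof}
Limits of nearest points are nearest points, so the sets
\[
V_C:=\{p\in X_\delta:\ f(A(p))\subset C\},\qquad C\subset B\text{ convex and open},
\]
are open. They cover $X_\delta$ by assumption. Triangulate $X_\delta$ so finely that every closed simplex
lies in some $V_C$. Order the vertices, and for each vertex $v$ choose $\Phi(v)\in f(A(v))$.

We extend $\Phi$ by induction over the skeleta. Let $v$ be the last vertex of a simplex and $q$ a point of the
opposite face. Send the segment $[q,v]$ at constant speed onto the minimizing geodesic from $\Phi(q)$ to
$\Phi(v)$. By induction, a simplex contained in $V_C$ is mapped into $C$. This geodesic is therefore unique, and
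so depends continuously on $q$. We obtain a continuous map $\Phi:X_\delta\to B$.

For $p\in\partial X_\delta$ we have $A(p)=\{p\}$, so $f(p)$ and $\Phi(p)$ lie in a common convex set.
The minimizing geodesics between them define a homotopy from $\Phi|_M$ to $f$. The homotopy extension
property finishes the proof.
\end{proof}

\section{Conclusion}

It remains to choose admissible functions adapted to each situation.

\begin{proof}[Proof of Theorem \ref{main}]
Take $\rho=1$, so that $S(\rho)\geq1$ everywhere. In each case we find a constant $\kappa>1$ such that
$K(\xi,\eta)\geq\kappa$ whenever $f(\xi)$ and $f(\eta)$ are far apart. By Proposition \ref{feet} with
$1<\theta<\kappa$, two such points never belong to the same set $A(p)$. In checking admissibility we drop the
first term of \eqref{defS}, which is non-negative. Recall also that pull-back by a Riemannian submersion with
minimal fibers commutes with the Laplacian and preserves the length of the gradient.

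\emph{Case (1).} Here $B=S^1_\lambda$ with $\lambda>2/\sqrt3$. Suppose that the distance $\tau$ between $f(\xi)$
and $f(\eta)$ lies in $[2\pi\lambda/3,\pi\lambda]$. Choose the arc length coordinate $t$ on $B$ so that
$f(\xi)=\tau/2$ and $f(\eta)=-\tau/2$. Let $\sigma_1=-\sigma_2$ be the pull-back of
$\lambda\sin(t/\lambda)$. Then
\[
S(\sigma_j)\geq-\tfrac2n\sin^2(t/\lambda)-\cos^2(t/\lambda)\geq-1,
\]
and therefore
\[
K(\xi,\eta)\geq\lambda^2\sin^2\frac{\tau}{2\lambda}\geq\frac{3\lambda^2}{4}>1.
\]
It follows that the diameter of $f(A(p))$ is less than one third of the length of $B$. Such a set lies in an
open half-circle, and Lemma \ref{extension} applies.

\emph{Case (2).} Let $t$ be the distance in $B$ from $f(\xi)$. On $\{t\leq\pi\}$ the function $t^2$ is smooth,
and Hessian comparison gives
\[
\Delta_Bt^2\leq2\dim(B)\,\tfrac t4\coth\tfrac t4\leq4n.
\]
Let $\sigma_\xi$ be the pull-back of a smooth function which equals $(\pi^2-t^2)/(3\pi)$ for $t\leq\pi$ and is
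negative elsewhere. On $\{\sigma_\xi>0\}$ we have
\[
S(\sigma_\xi)\geq-\frac89\left(1-\frac{t^2}{\pi^2}\right)-\frac{4t^2}{9\pi^2}\geq-1.
\]
If $\dist_B(f(\xi),f(\eta))\geq2\pi$, then $\sigma_\xi$ and $\sigma_\eta$ are positive on disjoint sets, so
$K(\xi,\eta)\geq\pi^2/9>1$. Thus every $f(A(p))$ has diameter less than $2\pi$, and Lemma \ref{extension}
applies.

\emph{Case (3).} Let $t$ now be the distance in $M$ from $\xi$. By Laplacian comparison,
$\Delta t^2\leq2n(1+at)$ on $M$ in the sense of distributions. We smooth $t^2$ by the heat flow, setting
$u:=e^{\epsilon\Delta}t^2$. The heat operator preserves positivity, commutes with $\Delta$, and satisfies
$|du|^2\leq e^{2(n-1)a^2\epsilon}e^{\epsilon\Delta}|dt^2|^2$ (see \cite[Section 3.2]{bgl}). Hence, uniformly
as $\epsilon\to0$,
\[
u=t^2+o(1),\qquad\Delta u\leq2n(1+at)+o(1),\qquad|du|^2\leq4t^2+o(1).
\]
Put $R:=4+9a$ and
\[
\sigma_\xi:=\frac{R^2-u}{3R\sqrt{1+aR}}.
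\]
On $\{\sigma_\xi>0\}$ we have $t\leq R+o(1)$, and
\[
S(\sigma_\xi)\geq-\frac{4(1+aR)(R^2-t^2)+4t^2}{9R^2(1+aR)}-o(1)\geq-\frac49-o(1).
\]
So $\sigma_\xi$ is admissible for $\epsilon$ small. If $\dist_h(\xi,\eta)>2R$, letting $\epsilon\to0$ gives
\[
K(\xi,\eta)\geq\frac{R^2}{9(1+aR)}>1,
\]
because $R^2-9aR=4R>9$. Thus $A(p)$ has diameter at most $8+18a$, and $f(A(p))$ has diameter at most
$(8+18a)/(2+3a)\leq6<2\pi$. We conclude again by Lemma \ref{extension}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Choose the representative $h$ equal to the product metric on $N\times D^k$. Let $y:N\times D^k\to D^k$ be the
projection, and set $|y|:=\infty$ on the rest of $M$. For $c\in D^k$ with $|c|<17$, let
$\sigma_c\in C^\infty(M)$ equal $(9-|y-c|^2)/6$ on $\{|y-c|\leq3\}$ and be negative elsewhere. It is admissible,
since on $\{\sigma_c>0\}$
\[
S(\sigma_c)\geq-\frac kn\cdot\frac{9-|y-c|^2}{9}-\frac{|y-c|^2}{9}\geq-1.
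\]
Let $\chi\in C^\infty(M)$ vanish on $\{|y|\leq16\}$ and equal $1$ on $\{|y|\geq17\}$. Fix $\epsilon\in(0,1)$ such
that $\epsilon\chi$ is admissible. Then choose a smooth $\rho:M\to[\epsilon,1]$ which equals $1$ on
$\{|y|\leq13\}$ and $\epsilon$ on $\{|y|\geq17\}$. Take $\delta$ as in Proposition \ref{feet} with $\theta=5/4$.

Suppose that $A(p)$ contains a point $\xi$ with $|y(\xi)|\leq4\pi$. Since $4\pi<13$, we have
$S(\rho)(\xi)\geq1$, and $\sigma_{y(\xi)}$ is positive only inside $\{|y|<16\}$. Let $\eta$ be another point of
$A(p)$.
\begin{itemize}
\item If $|y(\eta)|\geq17$, the functions $\sigma_{y(\xi)}$ and $\epsilon\chi$ show that
$K(\xi,\eta)\geq\frac32\epsilon=\frac32\rho(\xi)\rho(\eta)$.
\item If $|y(\eta)|<17$ and $|y(\eta)-y(\xi)|\geq6$, the functions $\sigma_{y(\xi)}$ and $\sigma_{y(\eta)}$ show
that $K(\xi,\eta)\geq\frac94\geq\frac94\rho(\xi)\rho(\eta)$.
\end{itemize}
Both contradict Proposition \ref{feet}. Therefore $A(p)\subset\{|y-y(\xi)|<6\}$.

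The map in the statement is homotopic to the following map $f:M\to S^k_4$. On $\{|y|\leq4\pi\}$, it is $y$
followed by the exponential map at the north pole. Elsewhere, its value is the south pole. As a function of $y$,
the map $f$ is $1$-Lipschitz. Hence $f(A(p))$ either is the south pole or lies in a ball of radius $6<2\pi$.
The theorem follows from Lemma \ref{extension} and the homotopy extension property.
\end{proof}

\section{Consequences}

Let $N^{n-1}$ be closed and connected, with scalar curvature at least $(n-1)(n-2)$, that of the unit sphere.
After rescaling, Theorem \ref{main}(1) applies to $N\times S^1_\lambda$ as soon as
\begin{equation}\label{threshold}
\lambda>2\sqrt{\frac{n}{3(n-2)}}.
\end{equation}
The circle then has infinite order in the first homology group of every filling. In particular, $N\times D^2$
carries no Poincar\'e--Einstein metric with this conformal infinity. For $n=3$, this means that a black hole over
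any $2$-sphere of Gaussian curvature at least $1$ has temperature at least $1/(4\pi)$.

To see how far this is from optimal, assume that $\Ric_N=(n-2)ch_N$ with $c\in\{0,1\}$. The metrics
\[
V^{-1}dr^2+V\,dt^2+r^2h_N,\qquad V=r^2+c-mr^{2-n},\qquad V(r_0)=0,
\]
of \cite{hp,birmingham} live on $N\times D^2$, and fill $N\times S^1_\lambda$ with
$\lambda=2r_0/(nr_0^2+(n-2)c)$. For $c=0$ every $\lambda$ occurs, so the positivity of the scalar curvature
cannot be dropped. For $c=1$ one obtains all $\lambda\leq1/\sqrt{n(n-2)}$. We do not determine the best constant
in \eqref{threshold}; for $n=3$ it lies between $1/\sqrt3$ and $2$.

More generally, let $N$ have positive scalar curvature and let $B$ be any closed connected manifold. For
$\lambda$ large, Theorem \ref{main}(2) applies to a multiple of $h_N+\lambda^2h_B$, so $B$ is a retract of every
filling. If $N$ is simply connected, the surjectivity theorem of \cite{wy,cg} then shows that every filling has
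fundamental group $\pi_1(B)$.

When both factors have positive scalar curvature, the filling must change its topology as $\lambda$ varies.
Indeed, if a single manifold $\oX$ with boundary $N\times B$ carried Poincar\'e--Einstein metrics for a very large
and for a very small value of $\lambda$, then both projections would extend to it. This would retract $\oX$ onto
its boundary, which is impossible. For example, no compact $5$-manifold with boundary $S^2\times S^2$ fills both
$S^2_1\times S^2_{10}$ and $S^2_{10}\times S^2_1$. The change of topology seen in \cite{auw} is thus forced for
all Einstein fillings, symmetric or not.

Theorem \ref{local} gives obstructions on other manifolds. Suppose that $\partial\oX$ contains a closed
submanifold $N$ of positive codimension, with trivial normal bundle, which admits positive scalar curvature.
Choose a conformal class containing $N\times D^k$ as in the theorem. If $\oX$ fills this class, smooth the
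extension $\oX\to S^k$ and take the preimage of a regular value near the image of $0\in D^k$. This is a compact
submanifold of $\oX$ bounded by a parallel copy of $N$. So whenever $N$ is non-zero in the mod $2$ homology of
$\oX$, some conformal class on $\partial\oX$ is not a conformal infinity of $\oX$.

Finally, the same preimage argument shows that under \eqref{threshold}, or in the setting of
Theorem \ref{local}, a filling can exist only if $N$ is null-cobordant. For instance, normalize $\CP^2$ by
$\Ric=3h_N$. The symmetric space $\CP^2\times S^1_\lambda$ has a filling for $\lambda\leq1/\sqrt{15}$, and has none
of any topology for $\lambda>2\sqrt5/3$. Likewise, the product of the unit $\RP^2$ with $S^1_\lambda$ has a filling
for $\lambda\leq1/\sqrt3$ and none for $\lambda>2$. (For $\lambda$ beyond an unspecified constant, the latter can
also be deduced from \cite{cyz} by passing to the orientation cover.) These give explicit homogeneous examples
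for the question on fillings of arbitrary topology raised in \cite{ghs}. Since every oriented surface bounds, the
argument yields no oriented example with $n=3$.

\end{document}
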